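\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\ov}{\overline}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\arccot}{arccot}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\bf Multiple Self-Similar Solutions to the Euler Equations}
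\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the planar incompressible Euler equations can have several self-similar solutions with the same initial data. The initial vorticity belongs to the class proposed by Bressan and Shen: it is non-negative, homogeneous of degree $-1/\mu$, smooth outside the origin, and supported on two opposite wedges of opening $\pi/4$. For every $n$ and every sufficiently large $\mu$, we find such a datum with at least $n$ self-similar solutions. The proof rests on an a posteriori estimate, valid on the entire plane, which turns the attracting fixed points of an explicit map of one real variable into exact solutions. No numerical computation is needed.
\end{abstract}

\section{Introduction}

In terms of its vorticity $\omega$, the motion of an ideal incompressible fluid in the plane is governed by
\begin{equation}\label{E}
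\omega_t+u\cdot\nabla\omega=0,\qquad
u(t,x)=\frac1{2\pi}\int\frac{(x-\xi)^\perp}{|x-\xi|^2}\,\omega(t,\xi)\,d\xi .
\end{equation}
We study scale invariant initial data, given in polar coordinates by
\begin{equation}\label{ID}
\omega(0,x)=\ov\omega(x)=r^{-1/\mu}\,\ov\Omega(\theta),
\end{equation}
where $\mu>1/2$ and
\begin{equation}\label{wedge}
0\le\ov\Omega\in C^\infty(\R),\qquad \ov\Omega(\theta+\pi)=\ov\Omega(\theta),\qquad
\ov\Omega=0\ \hbox{ on }[\pi/4,\pi].
\end{equation}
For even vorticities with this decay, the integral in (\ref{E}) converges at infinity as a principal value. Since $\ov\omega$ is unbounded, the uniqueness theorem of Yudovich \cite{Y} does not apply. A solution is self-similar if
\begin{equation}\label{SS}
\omega(t,x)=t^{-1}\Omega(x/t^\mu),\qquad u(t,x)=t^{\mu-1}\nabla^\perp\Psi(x/t^\mu).
\end{equation}
Its profile then satisfies
\begin{equation}\label{SSE}
(\nabla^\perp\Psi-\mu y)\cdot\nabla\Omega=\Omega,\qquad \Delta\Psi=\Omega,
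\end{equation}
and the initial condition becomes $\Omega-\ov\omega=o(|y|^{-1/\mu})$ as $|y|\to\infty$.

The data (\ref{ID})--(\ref{wedge}) were singled out by Bressan and Shen \cite{BS}, whose simulations suggested that one such datum can generate two self-similar solutions. As a step toward a proof, their main theorem gives an exact solution of (\ref{SSE}) near a Galerkin approximation. It applies on a bounded domain which excludes the singular points of the profile, and its hypotheses are left to be checked by computation.

Here we obtain an a posteriori result on the entire plane, singular points included, with an explicit scalar equation in the role of the finite dimensional problem. Its hypotheses can be checked by hand. This yields the following statement, contained in Theorem~\ref{t:main}.

\begin{quote}\it
For every $n\ge2$ there exists $\mu_0$ such that, for every $\mu\ge\mu_0$, some initial datum of the form (\ref{ID})--(\ref{wedge}) admits at least $n$ distinct self-similar solutions. Their vorticities are non-negative and lie in $L^p_{loc}$ for all $p<2\mu$. Any two of their velocities differ by a field of finite energy.
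\end{quote}

Near the origin, all of these solutions are close to a hyperbolic flow whose strain is much larger than $\mu$. Three regions play different roles.
\begin{itemize}
\item[(i)] In an inner region, thin layers of vorticity pass by the saddle point. The closer they pass, the longer they linger, and the more circulation accumulates. In turn, this circulation deflects the incoming layers. The resulting feedback has several equilibria.
\item[(ii)] In a middle region, a very small vorticity builds up the strain over many scales. Here characteristics are compared through the flux between them.
\item[(iii)] In an outer region, where the singularities may occur, the strain is below $3\mu/2$ at all relevant scales. Here an $L^2$ estimate is enough, and no description of the singularities is required.
\end{itemize}

\begin{remark}{\rm
The threshold $\mu_0$ is large and is not computed, and $\ov\Omega$ is specially designed. We do not treat every $\mu>1/2$. Nor do we validate the particular pair of solutions, with one and two spirals, computed in \cite{BS}.}
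\end{remark}

Section~\ref{s:2} describes the fixed point problem and the scalar equation. Section~\ref{s:3} collects estimates on the transport equation and on the Biot--Savart law. In Section~\ref{s:4} we construct the initial datum together with a reference solution. In Section~\ref{s:5} we construct the other solutions, review the choice of constants, and state the final theorem.

Self-similar spirals close to a radial vortex were constructed in \cite{El,SWZ,C1}, and local solutions adapted to the scenario of \cite{BS} in \cite{BM}. That scenario is revisited numerically in \cite{TS}. For $1/2<\mu<1$, the existence of at least one profile for large data is proved in \cite{C2,H1}. Homogeneous steady solutions with several sinks appear in \cite{CC}, and the linearization around homogeneous steady states is studied in \cite{Co1}. Non-uniqueness with $L^p$ vorticity was obtained by Vishik \cite{V} in the presence of a force, and in \cite{BCK} for some $p>1$ by convex integration. The recent papers \cite{C3,H2,Co2} reach every finite $p$ without a force. Their data have integrable vorticity, which homogeneous data cannot have. They consist of infinitely many vortices at separated scales, and the solutions are not self-similar. To our knowledge, the existence of two self-similar solutions of (\ref{E})--(\ref{ID}) had remained open, even without the sign and support conditions in (\ref{wedge}).

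Several of our tools are borrowed. A Lagrangian fixed point scheme with mollified velocity is used in \cite{H1}. The production of strain by vorticity filling a quadrant, and the expansion in Lemma~\ref{l:BS}, come from \cite{BC,KS}. The use of a small homogeneity exponent follows \cite{Elg}. Lemma~\ref{l:grad} adapts the vortex patch argument of \cite{BeC,Se}, and Lemma~\ref{l:L2} is a dual form of the energy estimate in \cite{Y}.

\section{Setting of the problem}\label{s:2}

Set $a=1/\mu\le1/8$. We identify $\R^2$ with $\mathbb C$, and write $y=e^{\ell+i\theta}$ and $\br y=\max\{1,|y|\}$. Stream functions and vorticities are even in $y$, and functions of the angle are $\pi$-periodic. We divide $\Psi,\Omega,\ov\Omega$ by $\mu$ and call the results $\psi,\Omega,f$. Then (\ref{SSE}) and the Biot--Savart law take the form
\begin{equation}\label{P}
\dv\bigl((\nabla^\perp\psi-y)\Omega\bigr)+(2-a)\Omega=0,\qquad
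\psi=G\Omega\doteq\frac1{4\pi}\int\log\Bigl|1-\frac{y^2}{\xi^2}\Bigr|\,\Omega(\xi)\,d\xi .
\end{equation}

A locally Lipschitz function $\psi$ is {\it admissible} if $|\nabla\psi|\le C\br y^{1-a}$ for some $C$. Fix a smooth radial probability density $\rho$ supported in the unit disc. For small $\eta>0$, define
\[
\M\psi(y)=\iint\psi(e^{\eta\xi}y+\eta\xi')\,\rho(\xi)\rho(\xi')\,d\xi\,d\xi',\qquad
q[\psi]=\nabla^\perp\M\psi-y .
\]
If $\psi$ is admissible, then $\M\psi$ is smooth and $|\nabla^k\M\psi|\le C_{k,\eta}\br y^{2-a-k}$ for $k\ge1$. Moreover, $\M$ does not increase the Dirichlet integral, and $\dv q[\psi]=-2$. Let $y(s,\vt)$ be the characteristic
\begin{equation}\label{char}
\dot y=q[\psi](y),\qquad \lim_{s\to-\infty}e^sy(s,\vt)=e^{i\vt}.
\end{equation}
We call $\vt$ its {\it label} and $s$ the {\it age}. The transported vorticity is defined by
\[
\Omega[\psi,f]\bigl(y(s,\vt)\bigr)=f(\vt)\,e^{as}.
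\]
We shall find several solutions of
\begin{equation}\label{FP}
\psi=G\,\Omega[\psi,f]
\end{equation}
with the same $f$, and then let $\eta\to0$.

\medskip
The finite dimensional problem is the equation $z=g(z)$, where
\begin{equation}\label{g}
g(z)=\frac1{4\pi}\int F(c)\,\log\Bigl|1+\frac zc\Bigr|\,dc .
\end{equation}
To interpret it, think of a reference solution whose vorticity near the origin equals $F(c)$ on the hyperbola $y_1y_2=c$. If each hyperbola is moved to $y_1y_2=c+z$, the circulation changes by $-8\pi g(z)$. We shall see that this moves the incoming characteristics by $g(z)$. This leads to the question:
\begin{itemize}
\item[{\bf (Q)}] {\it Does every attracting fixed point of $g$ correspond to an exact solution of (\ref{P}), with the same data at infinity as the reference solution?}
\end{itemize}
Let $0<\ve_0\le1/200$ be a small absolute constant, fixed in Lemma~\ref{l:lip}, and let $\sigma=\ve_0^2$. Our assumptions are as follows.
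\begin{itemize}
\item[{\bf (A1)}] {\it $F\in C_c^\infty(\R)$ and $0\le F\le\sigma$. The compact intervals $I_1,\dots,I_n$ are disjoint. For all $c\in\Supp F$ and $z\in\{0\}\cup I_1\cup\dots\cup I_n$ one has $|c+z|\ge10$.}
\item[{\bf (A2)}] {\it The function $g$ maps each $I_k$ into its interior.}
\end{itemize}

\noindent{\bf Example.} These assumptions can be met for every $n$. Let $P\not\equiv0$ be smooth, $1$-periodic and supported in $[0.7,0.8]+\mathbb Z$. Let $H\in C_c^\infty(1,\infty)$ satisfy $\int H(c)\,dc/c=4\pi$. Both can be chosen with values in $[0,\sigma]$. For a large integer $N$, take
\[
F(c)=P(c)\,{\bf 1}_{[-N,N]}(c)+H(c/N),\qquad I_k=[k-0.1,\,k+0.1].
\]
By the product formula for the sine, as $N\to\infty$ we have, uniformly on each $I_k$,
\[
g(z)\to z+h(z),\qquad h(z)=\frac1{4\pi}\int_0^1P(c)\log\Bigl|\frac{\sin\pi(c+z)}{\sin\pi c}\Bigr|\,dc .
\]
Here $h(k)=0$, and $h'(z)=\frac14\int_0^1P(c)\cot\pi(c+z)\,dc\in(-1,0)$ on $I_k$. Hence {\bf (A2)} holds for $N$ large. Replacing $F(c)$ by $F(c/100)$ and $I_k$ by $100I_k$ changes $g(z)$ into $100g(z/100)$, and gives {\bf (A1)} as well.

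\medskip
From now on $F$ and the intervals are fixed, and we set
\begin{equation}\label{LK}
\Lambda=1+2\max_k\max_{z\in I_k}|z|,\qquad K=100\Lambda\ve_0^{-2}+2\max_{c\in\Supp F}|c|.
\end{equation}
Three parameters remain: a large number $L$, which is approximately the strain near the origin, then $a$, and finally $\eta$. They are chosen in this order. We denote absolute constants by $C_0$. In Sections~\ref{s:4} and \ref{s:5}, constants $C$, and those implied by $O(\cdot)$ and $\asymp$, do not depend on $L,a,\eta$, while $C_L$ may depend on $L$. A quantity is $o(1)$ if it becomes arbitrarily small when $L$ is large, then $a$ is small, then $\eta$ is small. It is $o_a(1)$ if this happens for each fixed large $L$. All estimates are uniform over the classes of functions considered.

\section{Preliminary lemmas}\label{s:3}

\subsection{Solutions to the transport equation.}

Define the norm $[f]=\bigl(\frac1{2\pi}\int_0^{2\pi}|f|^{2/a}\bigr)^{a/2}\le\|f\|_{L^\infty}$.

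\begin{lemma}\label{l:tr}
Let $\psi$ be admissible and $f$ bounded. Set $q=q[\psi]$ and $\Omega=\Omega[\psi,f]$.
\begin{itemize}
\item[(i)] The map $(s,\vt)\mapsto y(s,\vt)$ is a $C^1$ diffeomorphism of $\R\times(\R/2\pi\mathbb Z)$ onto an open set of full measure, with $dy=e^{-2s}ds\,d\vt$. One has $\dv(q\Omega)+(2-a)\Omega=0$ in the sense of distributions on $\R^2$.
\item[(ii)] $|\Omega|$ is equimeasurable with $[f]\,|y|^{-a}$. In particular, for $1\le p\le8$ and $0<|E|<\infty$,
\begin{equation}\label{rea}
\Bigl(\frac1{|E|}\int_E|\Omega|^p\Bigr)^{1/p}\le2\,[f]\,\bigl(|E|/\pi\bigr)^{-a/2}.
\end{equation}
\item[(iii)] If $f$ is Lipschitz, then $\bigl|\Omega-f(\theta)|y|^{-a}\bigr|\le C|y|^{-2a}$ for $|y|\ge C$. Here $C$ depends only on $a$, on $\|f\|_{W^{1,\infty}}$ and on the admissibility constant.
\item[(iv)] Let $\psi_j\to\psi$ locally uniformly, with a common admissibility constant, and let $f_j\to f$ uniformly. Then the characteristics converge, $\Omega[\psi_j,f_j]\rightharpoonup\Omega$ in $L^8_{loc}$, and $G\Omega[\psi_j,f_j]\to G\Omega$ in $C^1_{loc}$.
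\end{itemize}
\end{lemma}

\noindent{\bf Proof. 1.} Put $u=q+y$. If $y(t)$ is a trajectory of $q$, then $x(t)=e^ty(t)$ solves $\dot x=e^tu(e^{-t}x)$. The right hand side is divergence free. Together with its gradient, it is $O(e^{at})$ as $t\to-\infty$, locally uniformly for $x\ne0$. Hence each $x_0\ne0$ is the limit at $-\infty$ of exactly one solution, and $x_0\mapsto x(0)$ is an injective, area preserving $C^1$ map. For $x_0=e^{-s+i\vt}$ we have $x(0)=y(s,\vt)$.

The same equation shows that every $y$ outside a large disc is attained, with $|x_0-y|\le C|y|^{1-a}$. The points which are not attained form a bounded invariant set. It has measure zero because $\dv q=-2$. Since $\Omega(y)=f(\arg x_0)|x_0|^{-a}$, this proves (ii), (iii) and the first part of (i).

\step2 For a test function $\zeta$ one has $\int\Omega\zeta=\iint f(\vt)e^{-(2-a)s}\zeta(y(s,\vt))\,ds\,d\vt$. If we replace $\zeta$ by $q\cdot\nabla\zeta-(2-a)\zeta$, the integrand becomes an exact derivative in $s$. This completes the proof of (i). The same formula, with Gronwall's lemma and dominated convergence, gives the weak convergence in (iv). The convergence of the stream functions follows by elliptic regularity, since (\ref{rea}) controls the tails of the integral in (\ref{P}) uniformly. \qed

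\subsection{Two regularity estimates.}

For $B\in\mathbb C$ let $Q_B(y)=-\frac12\Im(By^2)$. Then $\nabla^\perp Q_B=\ov{By}$, and $\nabla^2Q_B$ has operator norm $|B|$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. To a vorticity satisfying (\ref{rea}) we associate
\begin{gather*}
B_\Omega(\ell)=\frac i{2\pi}\int\chi(\log|\xi|-\ell)\,\frac{\Omega(\xi)}{\xi^2}\,d\xi,\qquad J(\ell)=-B_\Omega'(\ell),\\
N(\ell)=\sum_{j\ge3}e^{-j}\Bigl(e^{-2(\ell+j)}\int_{|\xi|<e^{\ell+j}}|\Omega|^8\Bigr)^{1/8}.
\end{gather*}
Notice that $|J|\le C_0N$ and $N\le C_0[f]e^{-a\ell}$.

\begin{lemma}\label{l:BS}
Fix $\ell$. On the disc $|y|\le e^{\ell+1}$, the field $v=\nabla(G\Omega-Q_{B_\Omega(\ell)})$ satisfies
\[
|v|\le C_0N(\ell)\,e^\ell,\qquad |v(y)-v(y')|\le C_0N(\ell)\,e^{\ell/4}|y-y'|^{3/4}.
\]
\end{lemma}

\noindent{\bf Proof.} By scaling, assume $\ell=0$. Since $\Omega$ is even, the region $|\xi|<e^2$ contributes to $G\Omega$ its Newtonian potential, up to a constant. This is estimated by the Calder\'on--Zygmund and Morrey inequalities. The same region contributes at most $C_0N$ to $B_\Omega$. For $|\xi|\ge e^2$, the kernel of $G\Omega-Q_{B_\Omega(0)}$ is $\frac1{4\pi}\bigl(\log|1-y^2/\xi^2|+\Re(y^2/\xi^2)\bigr)$. Its first two derivatives in $y$ are bounded by $C_0|\xi|^{-4}$, and we sum over annuli. \qed

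Away from the zeros of $q$, the transport equation gives more.

\begin{lemma}\label{l:grad}
Let $\psi$ solve (\ref{FP}) with $f$ smooth and $[f]\le1$, and set $q=q[\psi]$. At almost every $y=e^{\ell+i\theta}$ with $\ell\ge1$ and $|B_\Omega(\ell)|\le2$, one has
\[
\bigl|\nabla^2\psi(y)-\nabla^2Q_{B_\Omega(\ell)}\bigr|\le C_0\Bigl([f]\,\frac{|y|}{|q(y)|}+|\Omega(y)|\Bigr).
\]
\end{lemma}

\noindent{\bf Proof.} Let $y$ belong to the open set in Lemma~\ref{l:tr}(i), and rescale so that $|y|=1$. Let $\zeta$ be a cutoff supported in the disc of radius $1/2$ around $y$, equal to $1$ on the disc of radius $1/4$. Let $\psi_1$ be the Newtonian potential of $\zeta\Omega$. The function $\psi-Q_{B_\Omega(\ell)}-\psi_1$ is harmonic on the smaller disc, so by Lemma~\ref{l:BS} its Hessian at $y$ is bounded by $C_0[f]$. By the same lemma, $\|q\|_{C^{3/4}}\le C_0$ on the support of $\zeta$. With the constant vector ${\bf e}=q(y)$, the transport equation yields
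\[
\partial_{\bf e}(\zeta\Omega)=\dv\bigl(({\bf e}-q)\zeta\Omega\bigr)+\bigl(q\cdot\nabla\zeta-(2-a)\zeta\bigr)\Omega .
\]
By H\"older's inequality and (\ref{rea}) with $p=8$,
\[
|\partial_{\bf e}\nabla\psi_1(y)|\le C_0\int_{|\xi-y|<1/2}|\xi-y|^{-5/4}|\Omega(\xi)|\,d\xi\le C_0[f].
\]
A symmetric $2\times2$ matrix is controlled by its trace and by its action on one unit vector. Since $\Delta\psi_1(y)=\Omega(y)$, the conclusion follows. \qed

\subsection{Dependence on the vector field.}

\begin{lemma}\label{l:L2}
Let $\psi_1,\psi_2,\hat\psi$ be admissible and let $f$ be Lipschitz. Set $q_j=q[\psi_j]$, $\Omega_j=\Omega[\psi_j,f]$ and $\hat q=q[\hat\psi]$. If $\hat q+y$ has Lipschitz constant at most $3/2$, then
\[
\|\nabla G(\Omega_1-\Omega_2)\|_{L^2}\le3\sum_{j=1,2}\|(q_j-\hat q)\Omega_j\|_{L^2}.
\]
\end{lemma}

\noindent{\bf Proof.} Given a test function $\zeta$, let $\zeta_t=\zeta\circ\exp(t\hat q)$. The differential of $\exp(t\hat q)$ has norm at most $e^{t/2}$ and determinant $e^{-2t}$. Hence $\|\nabla\zeta_t\|_{L^2}\le e^{3t/2}\|\nabla\zeta\|_{L^2}$. By Lemma~\ref{l:tr}(i),
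\[
\frac d{dt}\Bigl(e^{-(2-a)t}\int\Omega_j\zeta_t\Bigr)=e^{-(2-a)t}\int\Omega_j\,(\hat q-q_j)\cdot\nabla\zeta_t .
\]
Since $\zeta_t$ is supported in a disc of radius $Ce^t$, Lemma~\ref{l:tr}(iii) gives $e^{-(2-a)t}\int(\Omega_1-\Omega_2)\zeta_t\to0$. We integrate over $t>0$ and use $(\frac12-a)^{-1}\le3$. By the Riesz representation theorem, $\Omega_1-\Omega_2=\Delta h$ for an even function $h$ whose gradient obeys the stated bound. The difference $h-G(\Omega_1-\Omega_2)$ is harmonic and even, and its gradient grows sublinearly in the mean. It is therefore constant. \qed

\section{Construction of a reference solution}\label{s:4}

\subsection{A class of stream functions.}

We first prescribe the approximate size $\ov S(\ell)$ of the strain at distance $e^\ell$ from the origin. Set
\[
\lambda=L^{-1/4},\qquad A_1=a^{9/8},\quad A_2=a^{1/2},\quad A_3=L^{-3},\quad A_4=\sigma,
\]
\[
\ov S(\ell)=a+\int_\ell^\infty m,\qquad
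m(\ell)=\frac{e^{-a\ell}}\pi\cdot
\begin{cases}A_1&\hbox{if }\ell>\ell_1,\\ A_2&\hbox{if }\ell_2<\ell\le\ell_1,\\ A_3&\hbox{if }\ell\le\ell_2.\end{cases}
\]
The points $\ell_2<\ell_1$ are determined by $\ov S(0)=L$ and $\ov S(\ell_2)=1+2\ve_0$. Define $\ell_\pm$ by $\ov S(\ell_\pm)=1\mp\ve_0$. As $a\to0$, the point $\ell_2\asymp L^4$ stays bounded, while
\begin{equation}\label{scales}
a^{1/2}\ell_-\to\pi\ve_0,\qquad a^{1/2}\ell_+\to3\pi\ve_0,\qquad a^{1/2}\ell_1\to\pi(1+2\ve_0).
\end{equation}
At very large distances we use the variable $\tau$ and the complex strain $B_0$ given by
\[
\tau=\frac{e^{-a\ell}}a,\qquad B_0(\ell)=\frac{ia\tau}{1-i\tau},\qquad \arg B_0=\frac\pi2+\arctan\tau .
\]
Define $\ell_0$ by $\tau(\ell_0)=L$, and $\ell_3$ by $e^{2\ell_3}=2K$. Thus $\ell_3<\ell_2<\ell_-<\ell_+<\ell_1<\ell_0$. We write $c_j=e^{2\ell_j}/2$, so that $c_3=K$. From the definitions,
\begin{equation}\label{mS}
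\ov S\ge a+\frac{a^{1/8}e^{-a\ell}}\pi,\qquad m\le\frac{\ov S^2}4,\qquad m\le L^{-2}\,\ov S,\qquad \int_{-2}^{\ell_0}\ov S\le Ca^{-7/8}.
\end{equation}
For the second inequality, note that $\ov S=a+m/a$ when $\ell>\ell_1$.

We look for $\psi$ in the form
\[
\psi(y)=Q_{B(\ell)}(y)+R(y),\qquad B=e^\beta=Se^{-2i\Theta},
\]
with $\beta:[-2,\infty)\to\mathbb C$ Lipschitz, and $R$ even and locally Lipschitz, with $R(0)=0$. On the disc $|y|<e^{-2}$ we replace $\ell$ by $-2$. Let $\iota=a^{1/20}$, and let $\kappa_0$ be a large constant depending on $L$, chosen below. The class $\K$ consists of the pairs $(\beta,R)$ such that
\begin{align}
&|\beta-\log B_0|\le\iota\,e^{\kappa_0(\tau-L)}&&\hbox{for }\ell\ge\ell_0,\label{K1}\\
&|\beta'|\le\iota^2,\qquad|\nabla R|\le\iota^2|B_0|e^\ell&&\hbox{for }\ell\ge\ell_0-1,\label{K2}\\
&|\log(S/\ov S)|\le10\lambda,\qquad|S'|\le\lambda^2S&&\hbox{for }\ell\le\ell_0,\label{K3}\\
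&|\Theta'|\le\min\{\lambda\ov S,\lambda^2\},\qquad|\nabla R|\le\lambda^2\ov Se^\ell&&\hbox{for }\ell\le\ell_0.\label{K4}
\end{align}
This class is convex, and compact for locally uniform convergence. It is not empty: take $R=0$, $B=B_0$ for $\ell\ge\ell_0$, and $B$ a constant multiple of $\ov S$ for $\ell\le\ell_0$. The corresponding functions $\psi$ have a common admissibility constant.

\subsection{Characteristics and choice of the initial datum.}

Fix an element of $\K$, let $q=q[\psi]$, and put $\alpha=\theta-\Theta(\ell)$.

\medskip\noindent{\bf The far field.} For $\ell\ge\ell_0$ we have $\dot\ell=-1+O(a)$. As a function of $\tau\in[0,L]$, the quantity $x=e^sy$ satisfies
\[
\frac{dx}{d\tau}=\frac{-i\,\ov x}{1+i\tau}+O\bigl(\iota e^{\kappa_0(\tau-L)}+\iota^2\bigr)|x|,\qquad x(0)=e^{i\vt}.
\]
Without the error term, this real-linear equation has the explicit solutions
\[
x^+=1-i\tau,\qquad x^-=(1-i\tau)\arccot\tau+i .
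\]
By Gronwall's lemma, $x$ differs from the real combination of $x^\pm$ with the same initial value by at most
\begin{equation}\label{gron}
C_L\,d(\tau),\qquad d(\tau)\doteq\kappa_0^{-1}\iota\,e^{\kappa_0(\tau-L)}+\iota^2,
\end{equation}
where $C_L$ does not depend on $\kappa_0$.

One has $|x^-|\asymp(1+\tau)^{-1}$ and $\tan\arg x^-=1/b-\cot b$, with $b=\arccot\tau$. So $\arg x^-$ decreases toward $0$, starting from
\[
\theta_*=\arctan(2/\pi)<\pi/4 .
\]
At $\tau=L$, both $\Theta$ and $\arg x^+$ equal $-\pi/2+O(1/L)$, while $\arg x^-=O(1/L)$. Consider a characteristic which crosses $\ell=\ell_0$ at an angle $\alpha_0\in[\pi/4,3\pi/4]$. Up to an error $o_a(1)$, it is a positive multiple of $x^-+px^+$, with $|p|\le CL^{-2}(|\alpha_0-\pi/2|+1/L)$. Therefore
\begin{equation}\label{far}
\vt=\theta_*+O(L^{-2}),\qquad\hbox{and}\qquad |\theta|\le\theta_*+C\lambda\ \hbox{ for all }\ell\ge\ell_0\ \hbox{ if }|\alpha_0-\pi/2|\le\lambda .
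\end{equation}

\noindent{\bf The hyperbolic region.} For $-1\le\ell\le\ell_0$, by (\ref{K3})--(\ref{K4}),
\begin{equation}\label{hyp}
\dot\ell+i\dot\theta=\frac qy=-1+Se^{-2i\alpha}+O(\lambda^2S),\qquad |\dot\alpha+S\sin2\alpha|\le\tfrac32\lambda S .
\end{equation}
Within this region, the cone $\mathcal C^+=\{|\alpha|\le\lambda\}$ is forward invariant and the cone $\mathcal C^-=\{|\alpha-\pi/2|\le\lambda\}$ is backward invariant, angles being taken modulo $\pi$. Outside these cones $|\dot\alpha|\ge\lambda S/3$. Consider the sector
\[
\W=\bigl\{\pi/4\le\alpha\le3\pi/4,\ \ |y|\sin\alpha\ge1/\sqrt2,\ \ \ell\le\ell_0\bigr\}.
\]
On $\W$ one has
\begin{equation}\label{height}
\frac d{ds}\log(|y|\sin\alpha)=-1-S+O(\lambda S).
\end{equation}
Hence characteristics leave $\W$ transversally through the arc $\Sigma=\partial\W\cap\{\ell<\ell_0\}$. Traced backward from $\Sigma$, they stay inside $\W$ until they reach the far field, and never return. The label is thus continuous and injective along $\Sigma$. It increases as we go from the side $\alpha=\pi/4$ to the side $\alpha=3\pi/4$, and it satisfies (\ref{far}). Moreover,
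\begin{equation}\label{age}
|s+\ell|\le Ca^{-7/8}\qquad\hbox{on }\ \W\cup\{\ell\ge\ell_+\}.
\end{equation}
Indeed, $|s+\ell|\le C_L$ in the far field, and $|1+\dot\ell|\le2S$ by (\ref{hyp}). We integrate, using (\ref{mS}) together with (\ref{height}) on $\W$, and $\dot\ell\le-\ve_0/2$ for $\ell\ge\ell_+$.

\medskip\noindent{\bf The initial datum.} For $1/2\le|c|<c_0$, let $P_c\in\Sigma$ be the point with $|y|^2=2|c|$, and with $\alpha=\pi/4$ if $c>0$, $\alpha=3\pi/4$ if $c<0$. Call $\vt(c)$ its label. On $[0,\pi)$ define
\begin{gather*}
f_0=\pi a^{3/4}\,{\bf 1}_{[0,a^{1/4}]},\qquad f_1=A_1{\bf 1}_{[0,\vt(c_1)]},\qquad f_2=A_2{\bf 1}_{[\vt(c_1),\vt(c_2)]},\\
f_3=A_3{\bf 1}_{[\vt(c_2),\vt(c_3)]},\qquad f_4(\vt(c))=F(c),
\end{gather*}
with $f_4=0$ at all other labels. The term $f_0$ creates the far field strain $B_0$. The terms $f_1,f_2,f_3$ increase the strain up to $L$, and $f_4$ supplies the layers.

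The sum $f^*=f_0+\dots+f_4$ has uniformly bounded variation. We can thus fix a non-negative mollifier supported in $[-a,a]$, independent of $\eta$ and of the element of $\K$, such that the mollification $f$ of $f^*$ satisfies $[f-f^*]\le a^{10}$. Then
\begin{equation}\label{fprop}
0\le f\le2\sigma,\qquad [f-f_3-f_4]\le2a^{1/2},\qquad \Supp f\subset[-a,\theta_*+o(1)]+\pi\mathbb Z .
\end{equation}

\subsection{A fixed point argument.}

\begin{lemma}\label{l:ref}
There is an element of $\K$ whose stream function $\psi^0$ solves (\ref{FP}) with the associated datum $f$. Setting $\Omega^0=\Omega[\psi^0,f]$, one has $B=B_{\Omega^0}$. Moreover, $\Theta(\ell)=\Theta(0)+o(1)$ for $-2\le\ell\le\ell_-$.
\end{lemma}

\noindent{\bf Proof.} Given an element of $\K$, let $J,N$ refer to $\Omega=\Omega[\psi,f]$, and $J_j,N_j$ to $\Omega[\psi,f_j]$. We call a function $\mathcal E\ge0$ {\it negligible} if, on $[-2,\ell_0]$,
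\begin{equation}\label{negl}
\mathcal E\le o(1)\,\ov S\min\{\lambda\ov S,\lambda^2\},\qquad \int_\ell^{\ell_0}\mathcal E\le o(1)\,\lambda\ov S(\ell).
\end{equation}
For example, $f-f^*$ contributes to $J$ and $N$ at most $Ca^{10}e^{-a\ell}$, which is negligible.

\step1 We first show that, for $j=2,3,4$, the term $f_j$ has little effect at scales $\ell\ge\ell_{j-1}$. Set $\gamma=\ov S/(1+\ov S)$ for $\ell\le\ell_0$, and $\gamma=0$ for $\ell>\ell_0$. The flux of $q$ through either side of $\W$, between $\ell'$ and $\ell'+d\ell'$, is $e^{2\ell'}|\dot\alpha|\,d\ell'\le2\ov Se^{2\ell'}d\ell'$. Let $\ell'\le\ell\le\ell_0$. By (\ref{height}), the characteristics crossing there first enter the disc $|y|\le e^\ell$ at most a time
\[
T=C+\int_{\ell'}^\ell\frac1{1+\frac23\ov S}\ \le\ C+(\ell-\ell')-\frac12\int_{\ell'}^\ell\gamma
\]
earlier. The total area which they sweep from then on is at most $e^{2T}/2$ times the flux. Hence the fraction of this disc on which $\Omega[\psi,f_j]\ne0$ is at most
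\[
C\int_0^{\ell_{j-1}}\ov S(\ell')\exp\Bigl(-\int_{\ell'}^\ell\gamma\Bigr)d\ell'\ \le\ CL\exp\Bigl(-\int_{\ell_{j-1}}^\ell\gamma\Bigr).
\]
For $\ell>\ell_0$ the same holds with an extra factor $C_L$. Since $\int_{\ell_1}^{\ell_0}\gamma\to\infty$ as $a\to0$, from (\ref{rea}) we deduce
\[
N_j(\ell)\le CL^{1/9}A_je^{-a\ell}\exp\Bigl(-\frac1{10}\int_{\ell_{j-1}}^\ell\gamma\Bigr)\qquad\hbox{for }\ell\ge\ell_{j-1}.
\]
In particular:
\begin{itemize}
\item $N_4\le CL^{1/9}e^{-\ell/20}$ on $[-2,\ell_-]$. Here $\ov S\ge1$, and $\ov S\ge L/2$ if $\ell\le L$.
\item $N_3\le CL^{-2}e^{-(\ell-\ell_2)/20}$ on $[\ell_2,\ell_-]$, where $\ov S\ge1$.
\item $N_2\le C_La^{1/2}\exp\bigl(-a^{1/8}(\ell-\ell_1)/C\bigr)$ on $[\ell_1,\ell_1+1/a]$, where $\ov S\asymp a^{1/8}$.
\end{itemize}
To the right of the respective intervals, each of these quantities is at most $a^{10}e^{-a\ell}$. Thus $N_4$, $N_3{\bf 1}_{\ell\ge\ell_2}$ and $N_2{\bf 1}_{\ell\ge\ell_1}$ are negligible.

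\step2 Next, we show that $|J_0|$ is negligible. A characteristic with label in $[0,a^{1/4}]$ crosses $\ell=\ell_0$ with $x=1-iL+o_a(1)$, hence inside $\mathcal C^+$. In this cone $\dot\ell\ge-1$ and $\frac d{ds}\log|x|=1+\dot\ell\ge0.9a$. Therefore it enters the disc $|y|\le e^{\ell+1}$, if at all, at an age $s$ with $e^{-s}\le Ce^\ell\tau^{-0.9}$. Since $\int_0^\pi f_0=\pi a$, Lemma~\ref{l:tr}(i) gives
\[
|J_0|\le Ca\,e^{-2\ell}\bigl(e^\ell\tau^{-0.9}\bigr)^{2-a}\le Ca^2\tau^{-3/4}.
\]
This is negligible because $\ov S\ge a$ and $\tau\ge\lambda^{-4}$.

\step3 We claim that, on $[-2,\ell_0]$ and for some negligible $\mathcal E$,
\begin{equation}\label{Jm}
|e^{2i\Theta}J-m|\le5\lambda m+\mathcal E,\qquad N\le C\bigl(a^{3/4}e^{-a\ell}+m\bigr)+\mathcal E .
\end{equation}
Consider first the four disjoint intervals $\mathcal T_j=\{\ell\in[-2,\ell_0]\,;\ |\int_{\ell_j}^\ell\gamma|\le\lambda^{-2}\}$, $0\le j\le3$. Notice that $[-2,\ell_3]\subset\mathcal T_3$. On these intervals we use $N_i\le CA_ie^{-a\ell}$.
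\begin{itemize}
\item $\mathcal T_0$ has length at most $C_L/a$, and on it $m+N_1\le C_La^{17/8}$.
\item $\mathcal T_1$ has length at most $C_La^{-1/8}$, and on it $\ov S\ge a^{1/8}/C$ and $m+N_1+N_2\le Ca^{1/2}$.
\item $\mathcal T_2$ and $\mathcal T_3$ have length at most $4L^{1/2}$, and on them $\ov S\ge1$ and $m+N_1+N_2+N_3\le CL^{-3}$.
\end{itemize}
All these contributions are negligible. With steps 1 and 2, this proves (\ref{Jm}) on the four intervals.

Now let $\ell\in(\ell_j,\ell_{j-1})$ lie outside them, with $1\le j\le3$. By steps 1 and 2, it suffices to consider $\Omega^*=\Omega[\psi,f_1+\dots+f_j]$. The bound on $N$ is then immediate. Take a point of the annulus $e^\ell\le|y|\le e^{\ell+1}$ outside $\mathcal C^\pm$. Its characteristic reaches a point $\pm P_c$, forward or backward in time, along an arc on which $\int S\,ds\le C/\lambda$. Along this arc, both $\int\gamma\,d\ell$ and $s+\ell$ vary by at most $C/\lambda$. Hence $c_j<|c|<c_{j-1}$, and $c$ has the sign of $\sin2\alpha$. By (\ref{age}), at such a point
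\[
\Omega^*=(1+o_a(1))\,\pi m(\ell)\,{\bf 1}_{\{\sin2\alpha>0\}}.
\]
The cones have total opening $8\lambda$. By Lemma~\ref{l:tr}(ii), $0\le\Omega^*\le(1+\sqrt a)\pi m(\ell)$ outside a set over which the integral of $\Omega^*$ is $o_a(1)\,me^{2\ell}$. Finally, $\Theta$ varies by at most $\lambda^2$ across the annulus, and
\[
\frac1{2\pi}\int_{\{\sin2\alpha>0\}}ie^{-2i\alpha}\,d\alpha=\frac1\pi .
\]
So the contribution of $\Omega^*$ to $e^{2i\Theta}J$ differs from $m$ by at most $(4\lambda+C\lambda^2+o_a(1))m$. This proves (\ref{Jm}).

\step4 In the far field, Lemma~\ref{l:tr}(i) gives
\[
J_0(\ell)=\frac i\pi\int_0^\pi f_0(\vt)\int\chi'(\log|y|-\ell)\,\frac{e^{as}}{x^2}\,ds\,d\vt .
\]
By step 1, the other terms contribute to $J$ at most $Ca^{9/8}e^{-a\ell}=Ca^{1/8}\cdot a^2\tau$. Since $-B_0'=ia^2\tau/(x^+)^2$, from (\ref{gron}) we obtain $|J+B_0'|\le C_La^2\tau\,d(\tau)$. Integrating from $\ell=+\infty$,
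\begin{equation}\label{Bfar}
|B_\Omega/B_0-1|\le C_L\,d(\tau)\qquad\hbox{for }\ell\ge\ell_0.
\end{equation}
Also, $N\le Ca^{3/4}e^{-a\ell}\le C_La^{3/4}|B_0|$ for $\ell\ge\ell_0-1$.

\step5 We now define a new pair $(\tilde\beta,\tilde R)$. Let $\tilde R=G\Omega-Q_{B_\Omega(\ell)}$. For $\ell\ge\ell_0$ let $\tilde\beta=\log B_\Omega$. For $\ell<\ell_0$ continue $\tilde\beta=\log\tilde S-2i\tilde\Theta$ by solving
\begin{equation}\label{polar}
\tilde S'=-\Re(e^{2i\Theta}J),\qquad \tilde\Theta'=\frac{\Im(e^{2i\Theta}J)}{2S}.
\end{equation}
Choose $\kappa_0$ equal to four times the constant in (\ref{Bfar}). Then the new pair satisfies (\ref{K1}). Lemma~\ref{l:BS} gives $|\nabla\tilde R|\le CNe^\ell$. Hence the bounds on $\tilde R$ follow from step 4, (\ref{mS}) and (\ref{Jm}).

Since $\tilde S(\ell_0)=(1+O(1/L))\ov S(\ell_0)$, by (\ref{Jm}) we have $|\tilde S-\ov S|\le7\lambda\ov S$ and $|\tilde S'|\le2m+\mathcal E$. This gives (\ref{K3}). The bound on $\tilde\beta'$ in (\ref{K2}) follows from step 4. Finally, $|\tilde\Theta'|\le(5\lambda m+\mathcal E)/(2S)$. By (\ref{mS}) this is at most $(\frac58+o(1))\lambda\ov S$, and also at most $\lambda^2$.

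Thus $(\tilde\beta,\tilde R)\in\K$. The labels $\vt(c)$, and hence $f$, depend continuously on $(\beta,R)$. By Lemma~\ref{l:tr}(iv) our transformation is continuous, and the Schauder--Tychonoff theorem gives a fixed point. There, (\ref{polar}) reads $B'=-J$. Hence $B=B_\Omega$ and $\psi=G\Omega$. An integration by parts using (\ref{negl}) gives
\[
\int_{-2}^{\ell_-}|\Theta'|\le\int_{-2}^{\ell_-}\frac{5\lambda m+\mathcal E}{\ov S}\le C\lambda\log L=o(1).
\]
\qed

\subsection{A Lipschitz approximation.}

From now on $S,\Theta,f$ refer to this fixed point, and $q^0=q[\psi^0]$. We have no useful bound on $\nabla q^0$ near the zeros of $q^0$. The next lemma is a sufficient substitute.

\begin{lemma}\label{l:lip}
If $\ve_0$ is a sufficiently small absolute constant, there is an admissible $\hat\psi$ such that $\hat q=q[\hat\psi]$ satisfies
\[
{\rm Lip}(\hat q+y)\le3/2,\qquad \|\hat q-q^0\|_{L^2}+\|\hat q-q^0\|_{L^\infty}\le M_0,
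\]
where $M_0$ depends on $L$ but not on $a$ or $\eta$.
\end{lemma}

\noindent{\bf Proof. 1.} Let $\psi_h$ be the usual mollification of $\psi^0$ at the scale $h=e^{-3\ell_+}$. By (\ref{scales}), $h^{-a}\to1$ as $a\to0$. We claim that
\begin{equation}\label{hess}
|\nabla^2\psi_h(y)-\nabla^2Q_{B(\ell)}|\le C_0\ve_0\qquad\hbox{for }\ell_2\le\ell\le\ell_++3 .
\end{equation}
Let $\mathcal S=\{\ell_--1\le\ell\le\ell_++1,\ |\sin\alpha|\le1/4\}$. If $y\notin\mathcal S$, then (\ref{hyp}) gives $|q^0|\ge\ve_0|y|/2$ within distance $h$ of $y$. Since $[f]\le2\ve_0^2$, the claim follows from Lemma~\ref{l:grad} and (\ref{rea}).

If $y\in\mathcal S$, we separate the nearby vorticity as in the proof of Lemma~\ref{l:grad}. This bounds the left hand side of (\ref{hess}) by
\[
C_0\sigma+C_0\int_{|\xi-y|<|y|/10}\frac{\Omega^0(\xi)}{h^2+|\xi-y|^2}\,d\xi .
\]
By (\ref{rea}) and (\ref{fprop}), the part $f-f_3-f_4$ contributes at most $C_0a^{1/2}$ on each of at most $C_0\ell_+$ dyadic scales. By (\ref{scales}) the total is at most $C_0\ve_0$.

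The domain of integration meets neither $\pm\W$ nor the far field. So a characteristic carrying $f_3+f_4$ can reach it only after crossing a point $\pm P_c$ with $|c|\le c_2$. Since $\dot\ell\le3\ve_0$ for $\ell\ge\ell_2$, this takes a time at least $(\ell_--\ell_2-2)/(3\ve_0)\ge4\ell_+$. These characteristics thus cover an area at most $C_Le^{-8\ell_+}$ in the domain of integration. By (\ref{rea}), they contribute at most $C_Lh^{-2}e^{-7\ell_+}=o_a(1)$. This proves (\ref{hess}).

\step2 For $\ell\ge\ell_+$ we have $|q^0|\ge\ve_0|y|/2$, and $\Omega^0\le4\sigma$ by (\ref{age}). By Lemma~\ref{l:grad}, the bound in (\ref{hess}) holds there for $\psi^0$ itself. Define $\hat\psi$ to be $Q_{B(\ell_2)}$ for $\ell\le\ell_2$, to be $\psi_h$ for $\ell_2+1\le\ell\le\ell_++2$, and to be $\psi^0$ for $\ell\ge\ell_++3$. On the two remaining annuli, interpolate by means of $\chi$.

By Lemma~\ref{l:BS}, the derivatives of the cutoffs add at most $C_0\sigma+o_a(1)$ to the Hessian. Hence $|\nabla^2\hat\psi|\le1+C_0\ve_0$, and we fix $\ve_0$ so that this is at most $5/4$. The same lemma gives $|\nabla(\hat\psi-\psi^0)|\le Ce^{-2\ell_+}$ for $\ell_2+1\le\ell\le\ell_++3$, and $|\nabla(\hat\psi-\psi^0)|\le C_L$ for $\ell\le\ell_2+1$. Applying $\M$, we obtain the conclusion. \qed

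\section{Construction of multiple exact solutions}\label{s:5}

We keep $f$ fixed, and seek further solutions $\psi^0+\vp$ of (\ref{FP}). These correspond to fixed points of
\begin{equation}\label{Ups}
\Upsilon(\vp)=G\bigl(\Omega[\psi^0+\vp,f]-\Omega^0\bigr).
\end{equation}

\subsection{The domain of the transformation.}

By Lemma~\ref{l:ref} and (\ref{K4}), there is a smooth function $\hat\Theta(\ell)$, equal to $\Theta(0)$ for $\ell\le\ell_-$ and constant for $\ell\ge\ell_0$, such that $|\hat\Theta-\Theta|+|\hat\Theta'|+|\hat\Theta''|=o(1)$ on $[-2,\ell_0]$. Identifying $y$ with $-y$, we use the coordinates
\[
w=X+iY=\tfrac12\,y^2e^{-2i\hat\Theta(\ell)},\qquad dy=\frac{dX\,dY}{2|w|}.
\]
By (\ref{hyp}), and because $S=O(a)$ in the far field, the characteristics of $q^0$ satisfy
\begin{equation}\label{w}
\dot w=2S|w|-2w+o(1)(1+S)|w|\qquad\hbox{for }|w|\ge1 .
\end{equation}
In particular,
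\begin{equation}\label{R}
\dot X\ge\frac{\ve_0}2(1+S)|w|\qquad\hbox{on }\ \mathcal R=\bigl\{|w|\ge1\,;\ \ell\le\ell_-\hbox{ or }X\le-|w|/3\bigr\}.
\end{equation}
So characteristics in $\mathcal R$ are graphs over $X$, with bounded slope. In the {\it core} $1\le|w|\le e^{L^2}$ we have $\dot w=2L|w|(1+o(1))$, and the slope is $o(1)$.

Let $X_*\ge e^{L^2}$ be a number depending only on $L$, fixed below. For $c\in\Supp F\cup\{c_2,c_3\}$, consider the characteristic of $q^0$ through $P_c$, where $w=ic(1+o(1))$. Traced backward, it enters $\mathcal C^-$ before reaching $\ell=\ell_--1$. Beyond that level it satisfies $X\le-0.4|w|$, by (\ref{far}) and because $\cos2\theta_*>0.42$. Since $\ell_-\to\infty$ as $a\to0$, it stays in $\mathcal R$ until $X=X_*$. We write it as
\[
w^0_c(X)=X+iY^0_c(X),\qquad -\infty<X\le X_* .
\]
The bound on the slope gives $|w^0_c|\asymp|c|+|X|$.

Set $\nu=1/(2L)$ and $M=M_0+L$. Introduce the linear functional
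\[
\Z(\vp)=-\frac1L\int_0^{\sqrt L}e^{-\vs}\,\vp\bigl(w^0_K(-e^{L\vs})\bigr)\,d\vs .
\]
For $1\le k\le n$, let $\K_k$ be the set of even $C^1$ functions $\vp$ with $\vp(0)=0$ such that
\begin{gather}
\|\nabla\vp\|_{L^2}\le M,\qquad \frac1{|E|}\int_E|\Delta\vp|^8\le1\ \hbox{ for every disc $E$ of radius $\ge1$},\label{C1}\\
|\vp|\le\Lambda L\br w^\nu,\qquad \Z(\vp)\in I_k .\label{C2}
\end{gather}
Here derivatives and discs refer to the variable $y$. Interior elliptic estimates on unit discs, and Poincar\'e's inequality on dyadic discs, show that (\ref{C1}) implies
\begin{equation}\label{C3}
|\nabla\vp|\le CM,\qquad |\vp|\le CM\log(2+|w|).
\end{equation}
Using (\ref{C2}) on the disc of radius $\sqrt L\br w^\nu$ around $y$, we also find
\begin{equation}\label{C4}
|\nabla\vp|\le C\sqrt L\,\br w^\nu .
\end{equation}
The set $\K_k$ is convex, and compact for locally uniform convergence. It is not empty. Indeed, if $z$ is the midpoint of $I_k$, the function $\vp=-2zL\bigl(1-(1+|w|^2/L)^{-\nu}\bigr)$ satisfies $\|\nabla\vp\|_{L^2}\le C\sqrt L$, $|\Delta\vp|\le C/\sqrt L$ and $\Z(\vp)=z+o(1)$.

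We now fix $W\ge e^{L^2}$, depending only on $L$, and then $X_*$, so that
\begin{equation}\label{WX}
M\log(2+r)\le r^\nu\quad\hbox{for all }r\ge W,\qquad\qquad X_*=MW .
\end{equation}

\subsection{Displacement of the characteristics.}

Let $\vp\in\K_k$, $z=\Z(\vp)$ and $q=q[\psi^0+\vp]$. The function $\M\vp$ obeys the pointwise bounds in (\ref{C2})--(\ref{C4}), up to a factor $1+O(\eta)$. The perturbation changes $\dot w$ by at most $C\sqrt L\,|w|^{1/2+\nu}$. Hence (\ref{w}) and (\ref{R}) hold for $q$ as well. We denote by $V^0$ and $V$ the values of $\dot X$ for the two fields. By (\ref{w}), the set $\{X\ge X_*,\ \ell\le\ell_+\}$ is forward invariant for both.

\begin{lemma}\label{l:disp}
Let $c\in\Supp F\cup\{c_2,c_3\}$. Up to $X=X_*$, the characteristic of $q$ with label $\vt(c)$ is a graph $w_c(X)=w^0_c(X)+iD(X)$ contained in $\mathcal R$, with $|w_c|\asymp|w^0_c|$ and
\begin{equation}\label{D}
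|D|\le\frac{CL}{1+S}\,|w^0_c|^\nu .
\end{equation}
If $c\in\Supp F$, then $w^0_c=X+ic+o(1)$ and $w_c=X+i(c+z)+o(1)$, uniformly for $X$ in bounded sets.
\end{lemma}

\noindent{\bf Proof. 1.} The two characteristics have the same label, so $D=o(|X|)$ as $X\to-\infty$. Consider a half line $(-\infty,X_1]$ on which $|D|\le\ve_0^2|w^0_c|$. The vertical segment from $w^0_c$ to $w_c$ then lies in $\mathcal R$. The flux of $q^0$ through it is
\[
\Phi(X)=\int_{Y^0_c}^{Y^0_c+D}\frac{V^0}{2|w|}\,dY .
\]
Put $p(X)=\M\vp(w_c(X))$. The flux of $q^0$ across the graph of $w^0_c$ vanishes. Since $q^0=q-\nabla^\perp\M\vp$, its upward flux across the graph of $w_c$ is $-dp$. The divergence theorem, with $\dv q^0=-2$, gives the exact identity
\begin{equation}\label{flux}
\Phi'-p'=-\int_{Y^0_c}^{Y^0_c+D}\frac{dY}{|w|}=-\kappa\,\Phi .
\end{equation}
Here $\kappa(X)$ is the value of $2/V^0$ at some point of the segment. Thus $Z=p-\Phi$ solves $Z'=\kappa(p-Z)$. As $X\to-\infty$ with all parameters fixed, $Z/|X|\to0$ and $\kappa=|X|^{-1}(1+O(|X|^{-a/2}))$. Therefore
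\begin{equation}\label{Zf}
Z(X)=\int_{-\infty}^X\kappa(X')\,\exp\Bigl(-\int_{X'}^X\kappa\Bigr)\,p(X')\,dX' .
\end{equation}

\step2 By (\ref{w})--(\ref{R}), $V^0$ varies along the segment by a factor at most $1.05$, and $|\dot w|\le2.1L|w|$. Hence
\begin{equation}\label{slow}
\Bigl|\frac d{dX}\log|w^0_c|^\nu\Bigr|\le0.6\,\kappa .
\end{equation}
Since $|p|\le1.1\Lambda L|w^0_c|^\nu$, we obtain
\begin{equation}\label{Zb}
|Z|\le3\Lambda L|w^0_c|^\nu,\qquad|\Phi|\le5\Lambda L|w^0_c|^\nu .
\end{equation}
By (\ref{R}) this gives (\ref{D}). In the core it gives $|D|\le6\Lambda|w^0_c|^\nu$. Recalling (\ref{LK}), we conclude that $|D|\le\frac12\ve_0^2|w^0_c|$ wherever $|w^0_c|\ge K/2$. By continuation, these bounds hold up to $X=X_*$ if $c\in\{c_2,c_3\}$, and up to $X=-K$ if $c\in\Supp F$.

\step3 Let $c\in\Supp F$. We evaluate (\ref{Zf}) at $X=-K$, setting $X'=-e^{L\vs}$. By (\ref{slow}), the range $\vs\ge\vs_1$ contributes at most $CLe^{-\vs_1/3}$, for each fixed $\vs_1$ and $L$ large. The range $\vs\le1/\vs_1$ contributes at most $CL/\vs_1$. In between, $\kappa\,|dX'|=(1+o(1))\,d\vs$.

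In this intermediate range, (\ref{flux}) also applies to the two reference curves $w^0_c$ and $w^0_K$, with $p=0$. It shows that $|w^0_c-w^0_K|\le C|X'|^{2/L}$. By (\ref{C4}) and (\ref{D}), we then have $p=\vp(w^0_K)+O(\sqrt L)$. Consequently
\[
Z(-K)=-L\,(z+o(1)).
\]
At $X=-K$ we also have $p=O(\sqrt L)$ by (\ref{C4}), and $\Phi=LD(1+o(1))$. Hence $D(-K)=z+o(1)$.

Slopes in the core are $o(1)$, and $|c|,|c+z|\ge10$. The last assertion of the lemma follows, and so does (\ref{D}) for $|X|\le K$. At $X=K$ the bounds (\ref{Zb}) hold again. By (\ref{slow}) they are propagated by the equation $Z'=\kappa(p-Z)$, and the continuation in step 2 proceeds up to $X_*$. \qed

\subsection{The induced stream function.}

\begin{lemma}\label{l:main}
For $\vp\in\K_k$ and $z=\Z(\vp)$, the function $\Upsilon(\vp)$ satisfies (\ref{C1}). Moreover, on the entire plane,
\begin{equation}\label{asy}
\Bigl|\Upsilon(\vp)+2L\,g(z)\bigl(1-\br w^{-1/L}\bigr)\Bigr|\le o(1)\,L\br w^\nu .
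\end{equation}
\end{lemma}

\noindent{\bf Proof. 1.} Let $\Omega=\Omega[\psi^0+\vp,f]$. By Lemma~\ref{l:tr}(ii), the $L^2$ norm of $\Omega$ on the set $\{\Omega>4\sigma\}$ is $o_a(1)$, and the same is true of $\Omega^0$. Lemmas~\ref{l:L2} and \ref{l:lip}, with (\ref{C3}), give
\[
\|\nabla\Upsilon(\vp)\|_{L^2}\le12\sigma(M+2M_0)+o_a(1)\le M .
\]
The second bound in (\ref{C1}) follows from (\ref{rea}). Therefore $\Upsilon(\vp)$ satisfies (\ref{C3}). By (\ref{WX}), this already proves (\ref{asy}) for $|w|\ge W$.

\step2 Fix a point $\hat w=\hat X+i\hat Y$ with $|\hat w|\le W$. Let $\chi_*$ be a standard radial cutoff, equal to $1$ for $|w|\le X_*/2$ and to $0$ for $|w|\ge X_*$. Put
\[
H(w)=\chi_*(w)\log|1-\hat w/w| .
\]
In the integral defining (\ref{Ups}), consider the part containing the factor $1-\chi_*$. Integrating by parts and using step 1, we bound it by $CM|\hat w|/X_*\le C$. Since $\hat\Theta$ is constant on the support of $\chi_*$, it follows that
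\begin{equation}\label{near}
\Upsilon(\vp)(\hat w)=\frac1{2\pi}\iint H(w)\,(\Omega-\Omega^0)\,\frac{dX\,dY}{2|w|}+O(1).
\end{equation}
The domain of integration does not depend on $a$. By (\ref{fprop}), the part $f-f_3-f_4$ contributes $o_a(1)$. By (\ref{age}), $e^{as}=1+o_a(1)$ at the points $P_c$ with $|c|\le c_2$. For the perturbed field, the function $e^{as}$ is equimeasurable with $|y|^{-a}$. Moreover, it is at least $1-o_a(1)$ on this domain, and the same holds for the reference field. Indeed, by (\ref{hyp}) and (\ref{C3}), $\dot\ell\ge-1-2S-CMe^{-\ell}$ for $\ell\ge0$, so that by (\ref{mS}) no characteristic enters the domain at an age $s<-Ca^{-7/8}$. We can thus replace $e^{as}$ by $1$ in both vorticities, at the cost of another error $o_a(1)$.

If $\varrho\ge1$ and $|w|\asymp\varrho$, then $|H|\le C|\hat w|/\varrho$ when $|\hat w|\ll\varrho$, and $|H-\log(|\hat w|/\varrho)|\le C$ when $|\hat w|\gg\varrho$. In the remaining case, $|H|\le C+\bigl|\log(|X-\hat X|/\varrho)\bigr|$. Taking suprema over those $Y$ for which $|w|\asymp\varrho$, we get
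\begin{equation}\label{ker}
\int_{|X|\le C\varrho}\sup_Y|H|\,dX\le C\varrho\log\Bigl(1+\frac{|\hat w|}\varrho\Bigr),\qquad
\int_{|X|\le C\varrho}\sup_Y\Bigl|H-\log^+\frac{|\hat w|}\varrho\Bigr|\,dX\le C\varrho .
\end{equation}
Below, sums over $\varrho$ run through the powers of $2$.

\step3 Characteristics do not cross, and those under consideration do not return after reaching $X=X_*$. Hence, in (\ref{near}), the vorticity carried by $f_3$ equals $A_3$ between the graphs with indices $c_3$ and $c_2$, and vanishes elsewhere. The two vorticities differ only on two strips, whose vertical width is at most $CL|w|^\nu$ by (\ref{D}). By (\ref{ker}), the contribution of $f_3$ is at most
\[
CA_3L\sum_\varrho\varrho^\nu\log\Bigl(1+\frac{|\hat w|}\varrho\Bigr)\le CA_3L^3\br{\hat w}^\nu=C\br{\hat w}^\nu .
\]

\step4 It remains to consider $f_4$. Let $c\in\Supp F$. Call $s^0(X)$ and $s(X)$ the ages along $w^0_c$ and $w_c$, after subtracting from both the age of $P_c$ in the reference flow. Set
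\[
b^0=\frac{e^{-2s^0}}{V^0(w^0_c)},\qquad b=\frac{e^{-2s}}{V(w_c)}.
\]
The flux of $q^0$ between $P_c$ and $P_{c+dc}$ is $|\dot\alpha|\,dc=L(1+o(1))\,dc$. By Lemma~\ref{l:tr}(i), the contribution of $f_4$ to (\ref{near}) is therefore
\begin{equation}\label{layer}
\frac L{2\pi}\int(1+o(1))\,F(c)\,\Xi(c)\,dc,\qquad \Xi(c)=\int_{-X_*}^{X_*}\bigl(H(w_c)\,b-H(w^0_c)\,b^0\bigr)\,dX .
\end{equation}

By (\ref{C4}), (\ref{R}) and the H\"older bound in Lemma~\ref{l:BS},
\[
\Bigl|\frac{V(w_c)}{V^0(w^0_c)}-1\Bigr|\le\frac{C\sqrt L}{1+S}\br X^{\nu-1/2}+C\Bigl(\frac{|D|}{\br X}\Bigr)^{3/4}.
\]
Observe that $L/(1+S)\le C|w|^\nu$ for all $|w|\ge1$: in the core $S\asymp L$, and beyond it $|w|^\nu\ge e^{L/2}$. Along the two curves we thus have, for all $X\le X_*$,
\begin{equation}\label{VV}
|D|\le C\br X^{2\nu},\qquad \frac1V+\frac1{V^0}\le\frac CL\br X^{\nu-1},\qquad
\Bigl|\frac1V-\frac1{V^0}\Bigr|\le\frac CL\br X^{3\nu-3/2}.
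\end{equation}
By (\ref{char}), $s-s^0\to0$ as $X\to-\infty$. Hence the delay $\delta_c=s(X_*)-s^0(X_*)$ is the integral of $1/V-1/V^0$. Lemma~\ref{l:disp} and dominated convergence give
\begin{equation}\label{delay}
L\delta_c=\frac12\int_\R\Bigl(\frac1{|X+i(c+z)|}-\frac1{|X+ic|}\Bigr)dX+o(1)=-\log\Bigl|1+\frac zc\Bigr|+o(1).
\end{equation}
By (\ref{VV}), we also have $|s-s^0-\delta_c{\bf 1}_{X>0}|\le CL^{-1}\br X^{3\nu-1/2}$.

For $-X_*\le X\le0$, (\ref{w}) gives $V^0\ge(4+\ve_0)|X|$. Hence $e^{-2s^0}\le C\br X^{1/2-\ve_0/10}$ on $[-X_*,X_*]$. Combining these bounds, on this interval we can write
\begin{equation}\label{split}
b-b^0=(e^{-2\delta_c}-1)\,b^0\,{\bf 1}_{X>0}+r,\qquad |r|\le\frac CL\br X^{-1-\ve_0/20}.
\end{equation}
By dominated convergence, as in (\ref{delay}), $L\int r\,dX=-\log|1+z/c|+o(1)$.

\step5 Put $\vs=L^{-1}\log\br{\hat w}$. According to (\ref{split}), $\Xi(c)$ is the sum of three terms. First,
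\[
|H(w_c)-H(w^0_c)|\le C|D|^{3/4}\bigl(|X-\hat X|^{-3/4}+\br X^{-3/4}\bigr),
\]
and therefore
\[
\int|H(w_c)-H(w^0_c)|\,b\,dX\le\frac CL\sum_\varrho\varrho^{3\nu-1/4}\le\frac CL .
\]
Second, by (\ref{ker}) and the decay of $r$,
\[
\int H(w^0_c)\,r\,dX=L\vs\int r\,dX+O(1/L)=-\vs\log\Bigl|1+\frac zc\Bigr|+o(1)(1+\vs).
\]
Third, for $X>0$ the function $b^0$ has bounded integral, and it varies by a bounded factor on each dyadic range of $\br X$. Also, $L^{-1}\log\br X=2s^0+o(1)$ as long as $s^0$ stays bounded. Hence (\ref{ker}) yields
\[
\frac1L\int_0^{X_*}H(w^0_c)\,b^0\,dX=\int_0^\infty(\vs-2s)^+e^{-2s}\,ds+o(1)(1+\vs)=\frac{\vs-1+e^{-\vs}}2+o(1)(1+\vs).
\]
This last quantity is multiplied by $L(e^{-2\delta_c}-1)=2\log|1+z/c|+o(1)$. Adding the three terms,
\[
\Xi(c)=-(1-e^{-\vs})\log\Bigl|1+\frac zc\Bigr|+o(1)(1+\vs).
\]
We insert this in (\ref{layer}) and recall (\ref{g}). Since $1+\vs\le2e^{\vs/2}=2\br{\hat w}^\nu$, we obtain (\ref{asy}). \qed

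\subsection{An existence theorem.}

Before stating the result, we review the order in which the constants were chosen.
\begin{itemize}
\item $\ve_0$ and $\sigma=\ve_0^2$ are absolute constants, fixed in Lemma~\ref{l:lip}. They make the $L^2$ estimate applicable.
\item $\Lambda$ and $K$ in (\ref{LK}) depend only on the scalar problem.
\item $L$ is large depending on the scalar problem and on the desired accuracy. It determines $\lambda,\nu,A_3,\kappa_0,M,W$ and $X_*$.
\item $a=1/\mu$ is any positive number below a threshold depending on all the above.
\item $\eta$ is any positive number below a threshold depending also on $a$.
\end{itemize}

\begin{theorem}\label{t:main}
Let $F$ and $I_1,\dots,I_n$ satisfy {\bf (A1)--(A2)}, and let $\ve>0$. There exist $L$ and $\mu_0$ with the following property. For every $\mu\ge\mu_0$ there are a function $\ov\Omega$ satisfying (\ref{wedge}), and distributional solutions $(\Omega_k,\Psi_k)$, $k=0,\dots,n$, of (\ref{SSE}) on the entire plane, such that:
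\begin{itemize}
\item[(i)] $\Omega_k$ is even and non-negative, $\Psi_k=G\Omega_k$, and $\Omega_k\in L^p_{loc}$ for all $p<2\mu$. Moreover, $\Omega_k-\ov\omega=O(|y|^{-2/\mu})$ at infinity, and $\nabla(\Psi_k-\Psi_0)\in L^2(\R^2)$.
\item[(ii)] Through (\ref{SS}), each pair yields a weak solution $\omega_k$ of (\ref{E}) with the same initial datum (\ref{ID}). Namely, $\|\omega_k(t)-\ov\omega\|_{L^p(\R^2)}\to0$ as $t\to0$, for $\mu<p<2\mu$.
\item[(iii)] For each $k\ge1$ there is $z_k\in I_k$ with $|g(z_k)-z_k|\le\ve$ such that, for all $y\in\R^2$,
\begin{equation}\label{final}
\Bigl|\frac{\Psi_k(y)-\Psi_0(y)}{\mu L}+2z_k\bigl(1-\br{y^2/2}^{-1/L}\bigr)\Bigr|\le\ve\,\br{y^2/2}^{1/(2L)} .
\end{equation}
\end{itemize}
In particular, for every $n$ and all sufficiently large $\mu$, some initial datum of the form (\ref{ID})--(\ref{wedge}) has at least $n$ distinct self-similar solutions.
\end{theorem}

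\noindent{\bf Proof. 1.} Let $\vp\in\K_k$ and $z=\Z(\vp)$. Since $\int_0^\infty e^{-\vs}(1-e^{-\vs})\,d\vs=1/2$, from (\ref{asy}) we deduce
\[
\Z(\Upsilon(\vp))=g(z)+o(1).
\]
By {\bf (A2)} this number lies in $I_k$. By (\ref{asy}) and (\ref{LK}), we also have $|\Upsilon(\vp)|\le\Lambda L\br w^\nu$. Together with the first assertion of Lemma~\ref{l:main}, this shows that $\Upsilon$ maps $\K_k$ into itself. It is continuous by Lemma~\ref{l:tr}(iv), so it has a fixed point $\vp_k$. Then $\psi^0+\vp_k$ solves (\ref{FP}) with the same $f$ as $\psi^0$, and $z_k=\Z(\vp_k)$ satisfies $g(z_k)=z_k+o(1)$.

\step2 Keep $L$ and $a$ fixed, and let $\eta\to0$. The data $f$ are bounded in every $C^j$, because the angular mollifier does not depend on $\eta$. The admissibility constants and the bounds in Lemma~\ref{l:tr}(ii)--(iii) are also uniform. Along a subsequence, $f$ converges smoothly, the numbers $z_k$ converge, and the $n+1$ vorticities converge weakly in $L^p_{loc}$ for all $p<2\mu$. The stream functions, and their images under $\M$, converge in $C^1_{loc}$ to the same limits. Hence we can pass to the limit in the transport equation, and obtain solutions of (\ref{P}). The bounds (\ref{C1}) and (\ref{asy}) are preserved.

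By (\ref{fprop}) and $\theta_*<\pi/4$, after a small rotation the limit datum satisfies (\ref{wedge}). Multiplying by $\mu$, we obtain (i) and (iii).

\step3 By (i), $\Omega_k-\ov\omega\in L^p(\R^2)$ for $\mu<p<2\mu$. Since $\ov\omega$ is homogeneous,
\[
\|\omega_k(t)-\ov\omega\|_{L^p}=t^{2\mu/p-1}\,\|\Omega_k-\ov\omega\|_{L^p}\to0\qquad\hbox{as }t\to0 .
\]
This proves (ii). Finally, evaluate (\ref{final}) at a point with $|y|^2=2e^L$. If $\ve$ is small compared with the distances between the intervals $I_k$, then $\Psi_1,\dots,\Psi_n$ take different values there. As $\Psi_k=G\Omega_k$, the vorticities are distinct. By the Example in Section~\ref{s:2}, the assumptions can be met for every $n$. \qed

\end{document}
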